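\documentclass[reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\p}{\partial}
\newcommand{\di}{\operatorname{div}}
\newcommand{\fei}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbf{R}}
\newcommand{\cN}{\mathcal{N}}

\begin{document}
\title[Transonic Shocks in General Nozzles]
{Global Uniqueness and Continuation of Transonic Shocks in General
Nozzles for Steady Potential Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a comparison principle for transonic shocks of steady
potential flow in nozzles of any dimension, with no symmetry or
smallness assumption on the nozzle, the supersonic flow or the
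solutions. If the gas leaves the nozzle normally, the exit potential
determines the shock uniquely. As this potential decreases, the shock
enters at the exit and moves monotonically upstream, and it can be
continued until it reaches the entry or the flow behind it becomes
sonic. In an infinite nozzle, distinct shock-fronts never meet. With
an entropy correction in the jump condition and an accelerating
supersonic flow, the downstream speed determines the shock. For a
conical inflow of large Mach number we construct shocks ahead of
diffusers of general shape. The proofs rest on a monotone conormal
problem obtained by a partial hodograph transform.
\end{abstract}
\maketitle

\section{Introduction and Main Results}

The subject of this paper is the existence and uniqueness of transonic
shocks in nozzles that are not close to any symmetric one. We consider
steady potential flow in $\R^n$, $n\ge2$, with an arbitrary smooth
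supersonic flow ahead of the shock.

For a polytropic gas with exponent $\gamma>1$ and Bernoulli constant
$b_0$, the velocity potential satisfies
\begin{equation}\label{eq}
\begin{gathered}
\di A(\nabla\fei)=0,\qquad A(v)=\rho(|v|^2)v,\\
\rho(q^2)=\Big(1+(\gamma-1)\big(b_0-\tfrac12q^2\big)\Big)^{\frac1{\gamma-1}}.
\end{gathered}
\end{equation}
The density vanishes at a speed $q_{\max}>0$. The eigenvalues of
$DA(v)$ are $\rho$ and $\rho(1-M^2)$, where
$M=|v|\rho^{(1-\gamma)/2}$ is the Mach number. The flow is subsonic
when $|v|<c_*:=q_{\max}\sqrt{(\gamma-1)/(\gamma+1)}$, and $A$ is
strongly monotone on each ball $\{|v|\le\kappa\}$ with $\kappa<c_*$.

Let $\Sigma\subset\R^{n-1}$ be a bounded smooth domain. A \emph{nozzle}
is a domain $\Omega\subset\R^n$ whose closure is the image of
$[0,1]\times\bar\Sigma$ under a smooth embedding. The two ends are the
entry $\Sigma^0$ and the exit $\Sigma^1$, and the lateral boundary is
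the wall $\Gamma$. We write $N$ for the outward unit normal. The
supersonic flow solves a hyperbolic problem which does not involve the
shock, so we regard it as given:

\medskip
\noindent$(H)$\quad $\Phi\in C^\infty(\bar\Omega)$ satisfies
$|\nabla\Phi|>c_*$ in $\bar\Omega$, $\nabla\Phi\cdot N=0$ on $\Gamma$,
$\Phi=0$ on $\Sigma^0$ and $\Phi=L>0$ on $\Sigma^1$. For some
$\ell\in(0,L]$, it solves \eqref{eq} with positive density in
$\{\Phi\le\ell\}$.
\medskip

If $\ell=L$, then $\Omega$ is any stream tube of any smooth supersonic
potential flow, cut off by two equipotential surfaces. If $\ell<L$, this
tube is followed by a \emph{diffuser} $\{\Phi>\ell\}$, which need not
carry a supersonic flow. There $\Phi$ only labels cross-sections
perpendicular to the wall, and $|\nabla\Phi|>c_*$ can be arranged by
relabeling them.

Courant and Friedrichs \cite[\S147]{CF} describe how a shock stands in
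a nozzle, and how it moves when the conditions at the exit change. The
multidimensional results known to us all depend on a symmetric
reference solution, and they are of two kinds. Those of the first kind
concern small perturbations of it. For potential flow these include the
work of Chen and Feldman \cite{ChF1,ChF2,ChF3}, the uniqueness theorem
of Xin and Yin \cite{XY} for a shock through a fixed point, and the work
of Bae and Feldman \cite{BF} on a non-isentropic model. For the Euler
system see, for example, \cite{FGX,LXY}. Results of the second kind
keep the data exactly symmetric and prove uniqueness among large
solutions. Chen and Yuan \cite{CY} treated straight ducts, Liu and Yuan
\cite{LY} cones, and Han, Long and Yuan \cite{HLY} surfaces of
revolution; see \cite{FLY} for plane Euler flows. In
\cite{CY,HLY,LY} explicit solutions serve as comparison functions, and
\cite{HLY} names the absence of such solutions as a basic obstacle for
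curved nozzles.

For purely subsonic flow much more is known. In general geometries it
exists and is unique until it becomes sonic somewhere; see Bers
\cite{Be} and Shiffman \cite{Sh}, and \cite{DXY} for nozzles. Starting
from the uniqueness question of \cite{LY}, we develop a theory of this
type for flows with a transonic shock.

The choice of the jump condition needs a comment. With the classical
Rankine--Hugoniot condition, $r^{n-1}\rho\,\p_r\fei$ is continuous
across a spherical shock. Hence the exit speed does not depend on the
position of the shock (see \cite[\S2.2]{BF} and \cite{HLY}). The strict
dependence stated in \cite[Lemma 1.1(2)(iv)]{LY} holds for Euler shocks,
which produce entropy, but not for this condition. To cover both
behaviors, we impose on a shock-front $S$ with normal $\nu$ the
conditions
\begin{equation}\label{rh}
\fei=\Phi,\qquad A(\nabla\fei)\cdot\nu=k\,A(\nabla\Phi)\cdot\nu.
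\end{equation}
Here $\nabla\fei$ is the velocity behind $S$, and $k$ satisfies:

\medskip
\noindent$(K)$\quad $0<k\in C^\infty(\bar\Omega)$,
$\nabla k\cdot\nabla\Phi\ge0$, and
$k|A(\nabla\Phi)|<\rho(c_*^2)c_*$ in $\{\Phi\le\ell\}$.
\medskip

\emph{The main case is $k\equiv1$, the classical Rankine--Hugoniot
condition.} A second example is
\begin{equation}\label{prandtl}
k=\frac{\rho(q_+^2)\,q_+}{\rho(q^2)\,q},\qquad q=|\nabla\Phi|,\quad
q_+=\frac{c_*^2}{q}\qquad\text{in }\{\Phi\le\ell\}.
\end{equation}
With this choice a normal shock obeys Prandtl's relation, as it does
for the full Euler system. Entropy corrections of this type are used in
computations \cite{HL}. Let $M$ and $M_+$ be the Mach numbers of $q$
and $q_+$. Since $M^2$ is an increasing convex function of $q^2$, we
have $d\log k/d\log q=M^2+M_+^2-2>0$. So if the supersonic gas
accelerates strictly, then \eqref{prandtl} has
$\nabla k\cdot\nabla\Phi>0$ and extends to a function satisfying $(K)$.

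Let $\mu>0$ solve the transport equation $\di(\mu\nabla\Phi)=0$ with
$\mu=\rho(|\nabla\Phi|^2)$ on $\Sigma^0$, and put $J=k\mu\nabla\Phi$.
Then $\di J\ge0$, and $J=kA(\nabla\Phi)$ in $\{\Phi\le\ell\}$.

\begin{definition}\label{def}
Let $\fei$ be Lipschitz on $\bar\Omega$, and set
$\Omega^-=\{\fei=\Phi\}$ and $\Omega^+=\bar\Omega\setminus\Omega^-$. We
call $\fei$ a \emph{transonic shock solution} if
\begin{itemize}
\item[(i)] $\Omega^-$ contains a neighborhood of $\Sigma^0$ in
$\bar\Omega$ and is contained in $\{\Phi<\ell\}$;
\item[(ii)] $\|\nabla\fei\|_{L^\infty(\Omega^+)}<c_*$;
\item[(iii)] for all Lipschitz $\zeta$ vanishing on $\Sigma^1$,
\begin{equation}\label{weak}
\int_{\Omega^+}\big(A(\nabla\fei)-J\big)\cdot\nabla\zeta
=\int_{\Omega^+}\zeta\,\di J.
\end{equation}
\end{itemize}
Its \emph{shock-front} is $S=\Omega^-\cap\overline{\Omega^+}$. For two
solutions we write $S_2\prec S_1$, and say that $S_2$ is \emph{strictly
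upstream} of $S_1$, if $\overline{\Omega_1^+}\subset\Omega_2^+$.
\end{definition}

Identity \eqref{weak} is the weak form of \eqref{eq} in $\Omega^+$,
together with the slip condition on $\Gamma$ and \eqref{rh}. For
$k\equiv1$ it says that $\fei$ is a weak solution of \eqref{eq} in the
whole nozzle. No regularity or graph property of $S$ is assumed.
Hypotheses $(H)$ and $(K)$ are in force throughout the paper.

\begin{theorem}[Regularity and comparison]\label{t1}
{\rm(1)} The front of a transonic shock solution is a connected
hypersurface, $C^\infty$ away from the wall and $C^{1,\alpha}$ up to it
for some $\alpha>0$. It is perpendicular to the wall. The potential is
locally $C^{1,\alpha}$ on $\overline{\Omega^+}\setminus\Sigma^1$, and
\eqref{rh} holds pointwise.

{\rm(2)} If two solutions satisfy $\fei_1\ge\fei_2$ on $\Sigma^1$, then
$\fei_1\ge\fei_2$ in $\Omega$, and either $\fei_1\equiv\fei_2$ or
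$S_2\prec S_1$. In particular a solution is determined by its values on
the exit.
\end{theorem}

Next we require that the gas leave the nozzle normally, that is,
\begin{equation}\label{exit}
\fei=L-\tau\quad\text{on }\Sigma^1
\end{equation}
for a constant $\tau$. Let $I$ be the set of those $\tau$ for which a
transonic shock solution with \eqref{exit} exists. This solution
$\fei_\tau$ is unique by Theorem \ref{t1}. We denote its front by
$S_\tau$.

\begin{theorem}[Existence and global continuation]\label{t2}
{\rm(1)} $I$ is a bounded open subset of $(0,\infty)$. The front
$S_\tau$ depends continuously on $\tau$ in $C^1$, and
$S_{\tau'}\prec S_\tau$ for $\tau'>\tau$. Every $\fei_\tau$ persists,
with a $C^1$-close front, under small smooth perturbations of
$(\Omega,\Phi,k)$ that respect $(H)$ and $(K)$.

{\rm(2)} If $\ell=L$, then $I$ has a component $(0,\tau_*)$ with
$\tau_*>0$. As $\tau\downarrow0$, $S_\tau$ tends to the exit. The fronts
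$S_\tau$, $0<\tau<\tau_*$, foliate the region between the exit and their
limiting position. As $\tau\uparrow\tau_*$,
\begin{equation}\label{alt}
\operatorname{dist}(S_\tau,\Sigma^0)\to0\qquad\text{or}\qquad
\|\nabla\fei_\tau\|_{L^\infty(\Omega_\tau^+)}\to c_*.
\end{equation}
\end{theorem}

In an infinite nozzle no exit condition has to be chosen. By this we
mean the case $\ell<L=\infty$, where the nozzle coincides outside a
bounded set with a straight \emph{outlet}
$\{X_1>R_0\}\times\Sigma^\infty$, on which $\Phi$ is an affine function
of $X_1$. A solution is now a function which satisfies (ii) and is a
solution in each finite part $\{\Phi<L'\}$, $L'>\ell$.

\begin{theorem}[Global uniqueness in an infinite nozzle]\label{t3}
Every solution in an infinite nozzle has a downstream speed
$v\in(0,c_*)$, in the sense that $\nabla(\fei-vX_1)$ is square
integrable in the outlet. Of two distinct solutions, one has its front
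strictly upstream of that of the other. Hence at most one solution has
its front through a given point. Moreover:

{\rm(1)} If $k\equiv1$, all solutions have the same $v$, and thus the
same back pressure.

{\rm(2)} If $\nabla k\cdot\nabla\Phi>0$ in $\{\Phi<\ell\}$, there is at
most one solution for each $v$, and $v_2<v_1$ if and only if
$S_2\prec S_1$.
\end{theorem}

Finally, take an infinite nozzle that begins with a cone
$\{r^0<r<r^1\}$ of arbitrary cross-section, as in \cite{LY}. Its
diffuser may bend, widen and narrow by any amount. We only ask that $r$
extend to a smooth function $R$ without critical points, such that
$\{R<r^1\}$ is the cone, $\nabla R\cdot N=0$ on $\Gamma$, and $R$ is an
increasing affine function of $X_1$ in the outlet.

\begin{theorem}[Existence with a general diffuser]\label{t4}
In such a nozzle let $k\equiv1$, and let the supersonic flow in the cone
be radial, with Mach number $M$ at the entry. For each $\delta_0>0$
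there is $M_0$ such that, for $M\ge M_0$, every point of the cone with
$r^0+\delta_0\le r\le r^1-\delta_0$ lies on the front of exactly one
transonic shock solution.
\end{theorem}

\begin{remark}
These results concern potential flows that are subsonic behind the
shock. They do not cover the Euler system, and \eqref{prandtl} gives
the Euler velocity jump only where the front is normal to the flow. We
also do not treat a pressure prescribed pointwise on a finite exit.
\end{remark}

The proofs are given in Section 2. For a non-uniform supersonic flow,
the linearized shock condition has a zeroth-order coefficient with no
sign in general, so the Hopf lemma argument of \cite{CY,LY} is not
available. We use the conservation form instead. Following Chen and
Feldman \cite{ChF1,ChF2}, who worked near a plane shock, we take
$\Phi-\fei$ as an independent variable. We show that this transform is
global for \emph{every} solution, and that it maps the subsonic
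velocities onto a \emph{convex} set on which the new flux is monotone.
A test function argument then gives the comparison principle with no
sign condition on that coefficient. A truncation in the spirit of
Shiffman \cite{Sh}, made after the transform, gives a problem that is
uniquely solvable for all $\tau$.

\section{Proof of main results}

The nozzle is finite until the proof of Theorem \ref{t3}. We split
elements of $\R\times\R^{n-1}$ as $P=(P_0,P')$ and put $e_0=(1,0)$.

\medskip
\textsc{Step 1. Coordinates.}
Near $\p\Sigma$ write $y=(\hat y,d)$, where $d$ is the distance from $y$
to $\p\Sigma$ and $\hat y$ is the nearest boundary point.

\begin{lemma}\label{coord}
There is a diffeomorphism $\Theta:[0,L]\times\bar\Sigma\to\bar\Omega$
such that $\Phi(\Theta(t,y))=t$, $\theta:=c_*\max|\p_t\Theta|<1$, and
$\p_d\Theta$ is normal to $\Gamma$ at $d=0$.
\end{lemma}

\begin{proof}
The field $\nabla\Phi/|\nabla\Phi|^2$ is tangent to $\Gamma$. Its flow
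from $\Sigma^0$ gives a diffeomorphism $\Theta_0$ with the first two
properties. On $\Gamma$ the normal $N$ is tangent to the level sets of
$\Phi$. Hence it is parallel to $D_y\Theta_0(\p_d+Z(t,\hat y))$ for a
smooth field $Z$ tangent to $\p\Sigma$ (with $Z=0$ if $n=2$). Let $\chi$
be a cutoff equal to $1$ near $0$ and supported in $[0,1)$. Using the
exponential map of $\p\Sigma$, set
\[
\Psi_t(\hat y,d)=\Big(\exp_{\hat y}\big(d\,\chi(d/\delta)Z(t,\hat y)\big),\,d\Big),
\]
and let $\Psi_t$ be the identity for $d\ge\delta$. This map preserves
$d$, and on each level set of $d$ it is $O(\delta)$-close to the
identity in $C^1$. So it is a diffeomorphism for small $\delta$. Also
$\p_t\Psi_t=O(\delta)$, and $\p_d\Psi_t=\p_d+Z$ at $d=0$. Take
$\Theta(t,y)=\Theta_0(t,\Psi_t(y))$ with $\delta$ small.
\end{proof}

In the coordinates $x=(t,y)$, let $G(x)$ be the inverse of the metric
matrix, $\omega\,dx$ the volume element, and $|p|_x^2=p\cdot G(x)p$. By
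Lemma \ref{coord},
\begin{equation}\label{p0}
c_*|p_0|\le\theta|p|_x.
\end{equation}
Define
\begin{gather*}
F(x,p)=\omega\rho(|p|_x^2)Gp,\qquad j(x)=\omega k\mu\,Ge_0,\\
s=\omega\di J\ge0,\qquad \sigma(t,y)=\int_0^ts(t',y)\,dt'.
\end{gather*}
Then \eqref{weak} reads
\begin{equation}\label{weak2}
\int_{\Omega^+}\big(F(x,D\fei)-j\big)\cdot D\zeta\,dx=\int_{\Omega^+}s\zeta\,dx.
\end{equation}
We extend $s$ by zero to $t\notin[0,L]$. All other coefficients,
including those defined below, are extended to be independent of $t$
for $t\le0$ and for $t\ge L$.

\medskip
\textsc{Step 2. The hodograph transform.}
Let $\fei$ be a solution with $|\nabla\fei|\le\kappa$ in $\Omega^+$,
where $0<\kappa<c_*$, and put $u=t-\fei$. Almost everywhere, $Du=0$ in
$\Omega^-$ and, by \eqref{p0}, $u_t\ge1-\theta$ in $\Omega^+$. Since
$u(0,y)=0$, it follows that $u\ge0$ and $\Omega^+=\{t>f(y)\}$ for a
function $f$ with $0<f<\ell$. If $t\ge f(y)$ and $\tilde t\ge t$, then
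for every $\tilde y$,
\[
(1-\theta)(\tilde t-t)\le u(\tilde t,y)-u(t,y)
\le u(\tilde t,\tilde y)-u(t,y)+C|\tilde y-y|.
\]
Thus $(t,y)\mapsto(z,y)=(u(t,y),y)$ is a bi-Lipschitz map of
$\{t\ge f(y)\}$ onto the closure of
\[
Q=\{(z,y):0<z<h(y),\ y\in\Sigma\},\qquad h=u(L,\cdot)>0.
\]
We call $\{z=h(y)\}$ the \emph{top} of $Q$. Let $t=T(z,y)$ be the
inverse, and let $\psi(z,y)=\fei(T(z,y),y)$. Then
\[
T=z+\psi,\qquad f=\psi(0,\cdot).
\]
In particular $f$ is Lipschitz and $S$ is its graph. With $P=D\psi$, the
chain rule gives
\[
D\fei=\frac{P}{1+P_0},\qquad Du=\frac{(1,-P')}{1+P_0},\qquad
dx=(1+P_0)\,dz\,dy.
\]
The $x$-gradient of a function $\zeta(z,y)$ is
$\zeta_zDu+(0,D_y\zeta)$. Hence \eqref{weak2} becomes
\begin{equation}\label{hod}
\int_Qa(T,y,D\psi)\cdot D\zeta=\int_Qs(T,y)(1+\psi_z)\zeta
\end{equation}
for all Lipschitz $\zeta$ vanishing on the top, where
\begin{gather*}
a(x,P)=E(P)V,\qquad V=F\Big(x,\frac{P}{1+P_0}\Big)-j(x),\\
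E(P)V=\big(V_0-P'\cdot V',\,(1+P_0)V'\big).
\end{gather*}
The bound $|\nabla\fei|\le\kappa$ takes the form $\cN(x,P)\le\kappa$,
where
\[
\cN(x,P)=|P|_x-\kappa P_0.
\]
Thus $\psi$ satisfies
\begin{equation}\label{adm}
\cN(T,y,D\psi)\le\kappa,\qquad 0<\psi(0,\cdot)<\ell,\qquad
T=L\ \text{on the top}.
\end{equation}

By \eqref{p0}, $\cN\ge(1-\theta)|P|_x$. So the set
$\{P:\cN\le\kappa\}$ is compact and convex. On it
$|P_0|\le\theta(1+P_0)$, and hence $1+P_0\ge1/(1+\theta)$. Therefore
the computation can be reversed. If a Lipschitz $\psi$ satisfies
\eqref{hod} and \eqref{adm}, then $(z,y)\mapsto(T,y)$ is bi-Lipschitz
onto $\{\psi(0,y)\le t\le L\}$. Setting $\fei(T,y)=\psi(z,y)$ there and
$\fei=t$ elsewhere, we obtain a transonic shock solution.

\medskip
\textsc{Step 3. Truncation.}

\begin{lemma}\label{trunc}
For each $\kappa\in(0,c_*)$ there are a field $\tilde a(x,P)$, smooth in
$P$ and Lipschitz in $x$, and constants $\lambda,\Lambda>0$, such that
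$\tilde a=a$ where $\cN\le\kappa$, and
\begin{equation}\label{struct}
\xi\cdot D_P\tilde a\,\xi\ge\lambda|\xi|^2,\qquad
|D_P\tilde a|\le\Lambda,\qquad
|\tilde a|+|D_x\tilde a|\le\Lambda(1+|P|)
\end{equation}
for all $x,P,\xi$. In the coordinates $(\hat y,d)$, bounds of the same
form hold after reflection across $d=0$.
\end{lemma}

\begin{proof}
Choose $\eps>0$ such that $|P|_x<c_*(1+P_0)$ on
$\{\cN\le\kappa+2\eps\}$. The derivative of $P/(1+P_0)$ in the direction
$\xi$ is $(1+P_0)^{-2}E^\top\xi$. Differentiating the factor $E$ in
$a=EV$ gives $(-\xi'\cdot V',\,\xi_0V')$, which is orthogonal to $\xi$.
Therefore
\begin{equation}\label{mono}
\xi\cdot D_Pa\,\xi=(1+P_0)^{-2}(E^\top\xi)\cdot D_pF\,(E^\top\xi)
\ge\lambda|\xi|^2
\end{equation}
on this compact set, because $E$ is invertible and $D_pF$ is positive
definite there.

Let $H=\cN^2/2$. For $P\ne0$, $D_P^2\cN$ is nonnegative with kernel
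$\R P$, and $D_P\cN\cdot P=\cN>0$. Hence
$D_P^2H=D_P\cN\otimes D_P\cN+\cN D_P^2\cN$ is positive definite. By
homogeneity it is bounded and uniformly positive. Take a smooth
$\chi_1$ equal to $1$ on $(-\infty,\kappa+\eps]$ and supported in
$(-\infty,\kappa+2\eps)$. Take a smooth nondecreasing $\chi_2$ equal to
$0$ on $(-\infty,\kappa]$ and to $1$ on $[\kappa+\eps,\infty)$. Put
\[
\tilde a=\chi_1(\cN)\,a+C_1\chi_2(\cN)\,D_PH.
\]
We have $D_P(\chi_2(\cN)D_PH)\ge\chi_2(\cN)D_P^2H$. So the first bound
in \eqref{struct} follows from \eqref{mono} where $\cN\le\kappa+\eps$,
and it holds elsewhere if $C_1$ is large. The other bounds follow from
compactness and homogeneity.

Under a change of the variables $y$, $\tilde a$ keeps its form, except
that $C_1$ is multiplied by the Jacobian. Let $\mathcal R$ reverse the
sign of the $d$-component. At $d=0$, Lemma \ref{coord} gives
$\mathcal RG=G\mathcal R$, and hence $\mathcal Rj=j$. Also
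$E(\mathcal RP)=\mathcal RE(P)\mathcal R$. Thus
$\tilde a(x,\mathcal RP)=\mathcal R\tilde a(x,P)$ at $d=0$. The
extension
\[
\tilde a(t,\hat y,-d,P)=\mathcal R\,\tilde a(t,\hat y,d,\mathcal RP)
\]
is therefore continuous across $d=0$, and it inherits the bounds.
\end{proof}

By the \emph{truncated equation} we mean \eqref{hod} with $\tilde a$ in
place of $a$ and with $T=z+\psi$. Since
$s(T,y)(1+\psi_z)=\p_z[\sigma(T,y)]$, it is equivalent to
\begin{equation}\label{tr}
\int_Q\big[\tilde a(T,y,D\psi)+\sigma(T,y)e_0\big]\cdot D\zeta
+\int_\Sigma\sigma(\psi(0,y),y)\,\zeta(0,y)\,dy=0.
\end{equation}
The even extension of a solution across $d=0$ solves the reflected
equation.

\medskip
\textsc{Step 4. Regularity and comparison.}
We use the following classical estimate. It combines local boundedness
and interior regularity \cite[Chapters 4 and 10]{LU} with the boundary
estimates of \cite[Theorems 1 and 2]{Li}, in their local form.

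\begin{lemma}\label{reg}
Let $\mathbf a(Y,v,P)$ be $C^1$ in $P$ and satisfy \eqref{struct}, with
$(Y,v)$ in place of $x$. Let $v\in H^1$ be a weak solution of
\[
\di\mathbf a(Y,v,Dv)=g,\qquad |g|\le\Lambda(1+|Dv|),
\]
either in the unit ball, or in the unit half-ball with $v=0$ or zero
conormal flux on the flat side. Then $v$ is $C^{1,\alpha}$ on the closed
concentric ball or half-ball of radius $1/2$. The exponent and the norm
are controlled by $n$, $\lambda$, $\Lambda$ and $\|v\|_{L^2}$.
\end{lemma}

After reflection at the wall, this applies to the truncated equation at
all points of $\bar\Sigma\times\{z=0\}$ and at interior and wall points
of $Q$. It also applies on a flat top where $\psi$ is constant. The test
function in the next lemma is that of \cite[Theorem 10.7]{GT}.

\begin{lemma}\label{comp}
Let $\psi_1,\psi_2$ be Lipschitz solutions of \eqref{tr} in $Q$, with
$\psi_2\le\psi_1$ on the top. Then either $\psi_2\equiv\psi_1$, or
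$\psi_2<\psi_1$ at every point of $\bar Q$ off the top.
\end{lemma}

\begin{proof}
The difference $w=\psi_2-\psi_1$ satisfies
\begin{equation}\label{lin}
\int_Q(B\,Dw+b\,w)\cdot D\zeta+\int_\Sigma\beta(y)(w\zeta)(0,y)\,dy=0.
\end{equation}
Here $B$, $b$ and $\beta$ are bounded,
$\xi\cdot B\xi\ge\lambda|\xi|^2$, and $\beta\ge0$ because $\sigma$ is
nondecreasing in $t$. Take $\zeta=\eps^{-1}-(\eps+w^+)^{-1}$, where
$w^+=\max(w,0)$. The boundary term is nonnegative, so
\[
\lambda\int_Q\frac{|Dw^+|^2}{(\eps+w^+)^2}
\le C\int_Q\frac{|Dw^+|}{\eps+w^+}.
\]
Thus the gradient of $\log(1+w^+/\eps)$ is bounded in $L^2$, uniformly
in $\eps$. This function vanishes on the top, so it is itself bounded in
$L^2$. Letting $\eps\to0$ gives $w^+=0$.

Now write the boundary term in \eqref{lin} as
$-\int_Q\beta(y)\p_z(w\zeta)$. Then $-w\ge0$ solves a uniformly elliptic
linear equation in divergence form, with bounded coefficients and zero
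conormal flux on $z=0$ and on the wall. Even reflection across these
faces preserves this class of equations. By Harnack's inequality
\cite[Theorem 8.20]{GT}, the zero set of $w$ is relatively open in
$\bar Q$ with the top removed. That set is connected, and the lemma
follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
(1) The transform $\psi$ of $\fei$ solves the truncated equation. By
Lemma \ref{reg}, it is locally $C^{1,\alpha}$ off the top, and so is its
even extension. In particular $\p_d\psi=0$ at $d=0$, so $S$ is
perpendicular to $\Gamma$. Away from the wall the coefficients of
\eqref{hod} are smooth, and difference quotients and Schauder estimates
show that $\psi$ is smooth up to $z=0$. Since $T_z\ge1/(1+\theta)$,
these properties pass to $\fei$. To obtain \eqref{rh}, test \eqref{weak}
with $\zeta\,(1-u/\eps)^+$ and let $\eps\to0$.

(2) Transform both solutions with the same $\kappa$. The hypothesis says
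that $h_1\le h_2$. So $Q_1\subset Q_2$, and $\psi_2$ solves \eqref{tr}
in $Q_1$. On the top of $Q_1$ we have $T_2\le L=T_1$. Lemma \ref{comp}
gives $T_2\le T_1$ in $Q_1$. This means that $u_2\ge u_1$ in
$\Omega_1^+$, while $u_2\ge0=u_1$ elsewhere. Hence $\fei_1\ge\fei_2$. If
$T_2\equiv T_1$ in $Q_1$, then $T_2=L$ on the top of $Q_1$, so $h_2=h_1$
and $\fei_2\equiv\fei_1$. Otherwise
$f_2=T_2(0,\cdot)<T_1(0,\cdot)=f_1$ on $\bar\Sigma$, that is,
$S_2\prec S_1$.
\end{proof}

\medskip
\textsc{Step 5. Solution of the truncated problem.}
Condition \eqref{exit} means that $h\equiv\tau$. Let
$Q_\tau=(0,\tau)\times\Sigma$, and fix $\kappa$.

\begin{lemma}\label{solve}
For every $\tau>0$, \eqref{tr} has exactly one solution
$\psi_\tau\in H^1(Q_\tau)$ equal to $L-\tau$ on the top. It belongs to
$C^{1,\alpha}(\bar Q_\tau)$. After rescaling $z$, it depends
continuously on $\tau$ in $C^1$.

Let $\varrho=\min(\tau,1)$. If
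$\int_{Q_\tau\cap B}|D\psi_\tau|^2\le C_2\varrho^n$ for all balls $B$ of
radius $\varrho$ centered in $\bar Q_\tau$, then
\begin{equation}\label{holder}
\sup|D\psi_\tau|+\varrho^\alpha[D\psi_\tau]_\alpha\le C,
\end{equation}
where $\alpha$ and $C$ depend only on $C_2$, $\lambda$, $\Lambda$,
$\sup s$ and $\Sigma$.
\end{lemma}

\begin{proof}
Given $(v,v_0)\in L^2(Q_\tau)\times L^2(\Sigma)$, replace $T$ by $z+v$
and $\psi(0,y)$ by $v_0$ in \eqref{tr}. The resulting operator is
Lipschitz and strongly monotone, so there is a unique solution $\psi$
with the required value on the top. Since $\tilde a(\cdot,0)$ and
$\sigma$ are bounded, testing with $\psi-(L-\tau)$ bounds $\psi$ in
$H^1$ independently of $(v,v_0)$. So the map
$(v,v_0)\mapsto(\psi,\psi|_{z=0})$ has precompact range. It is
continuous, by strong monotonicity and dominated convergence. Schauder's
fixed point theorem gives a solution.

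To prove \eqref{holder}, reflect at the wall and cover $\bar Q_\tau$ by
balls and half-balls with radii $\varrho'\le\varrho$ comparable to
$\varrho$. In one with center $Y_0$, apply Lemma \ref{reg} to
$(\psi(Y_0+\varrho'Y)-\bar\psi)/\varrho'$. Here $\bar\psi=L-\tau$ at the
top, and $\bar\psi$ is the local mean of $\psi$ otherwise. The scaling
does not worsen the structure constants, and Poincar\'e's inequality
supplies the $L^2$ bound.

In particular every $H^1$ solution is $C^{1,\alpha}$, so Lemma
\ref{comp} gives uniqueness. The $H^1$ bound, and hence \eqref{holder},
is locally uniform in $\tau>0$. Continuity follows from compactness and
uniqueness.
\end{proof}

By Step 2, \emph{a solution with \eqref{exit} and with speed at most
$\kappa$ behind the shock exists if and only if $\psi_\tau$ satisfies
\eqref{adm}.}

\begin{proof}[Proof of Theorem \ref{t2}]
(1) For $\tau\in I$ we have $0<\tau=u(L,y)\le(1+\theta)L$. Choose
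$\kappa$ strictly between $\|\nabla\fei_\tau\|_{L^\infty(\Omega^+)}$ and
$c_*$. Then all inequalities in \eqref{adm} are strict for $\psi_\tau$.
By Lemma \ref{solve} they remain true for nearby values of $\tau$, and
the front varies continuously in $C^1$. The ordering follows from
Theorem \ref{t1}.

Suppose that a sequence of data converges smoothly to $(\Omega,\Phi,k)$.
Lemmas \ref{coord} and \ref{trunc} can then be carried out with the same
cutoffs and constants for all late terms, and $\tilde a$ and $\sigma$
converge locally uniformly. By \eqref{holder} and uniqueness, the
truncated solutions converge in $C^1$. So they eventually satisfy
\eqref{adm}.

(2) We first show that all small $\tau$ belong to $I$. On the exit let
$q(y)=|\nabla\Phi|$. By $(K)$ there is a smooth $q_+(y)\in(0,c_*)$ with
$\rho(q_+^2)q_+=|J|$. Fix $\kappa\in(\max q_+,c_*)$ and put
$\pi(y)=q_+/(q-q_+)$. The gradient $P=\pi e_0$ corresponds to the
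velocity $(q_+/q)\nabla\Phi$. Therefore
\begin{equation}\label{normal}
\cN(L,y,\pi e_0)<\kappa,\qquad \tilde a(L,y,\pi e_0)=0.
\end{equation}
For $\tau\le1$ set
\[
\psi_*=L-\tau-(\tau-z)\pi(y),\qquad W=\psi_\tau-\psi_*.
\]
Then $W=0$ on the top, $D\psi_*=\pi e_0+O(\tau)$, and
$|T-L|\le|W|+C\tau$. By \eqref{normal} and \eqref{struct},
\[
|\tilde a(T,y,D\psi_*)|\le C(\tau+|W|).
\]
Let $\eta=\exp(-\delta|y-y_0|/\tau)$, with $y_0\in\bar\Sigma$ and
$\delta\le1$. Test the truncated equation, in the form \eqref{hod}, with
$\eta W$. This gives
\begin{align*}
\lambda\int\eta|DW|^2\le C\int\eta\Big[&(\tau+|W|)|DW|+(1+|DW|)|W|\\
&+\frac\delta\tau\big(|DW|+\tau+|W|\big)|W|\Big].
\end{align*}
Write $\|g\|^2=\int\eta|g|^2$. As $\eta$ does not depend on $z$, we have
$\|W\|\le\tau\|DW\|$. Hence
\[
\lambda\|DW\|^2\le C(\delta+\tau)\|DW\|^2+C\tau\|1\|\,\|DW\|.
\]
Fix a small $\delta$. For small $\tau$ we obtain
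$\|DW\|^2\le C\tau^2\|1\|^2\le C\tau^{n+2}$. Since $y_0$ is arbitrary,
\[
\int_{Q_\tau\cap B}|DW|^2\le C\tau^{n+2}
\]
for every ball $B$ of radius $\tau$ centered in $\bar Q_\tau$. Now
\eqref{holder} bounds $\tau^\alpha[DW]_\alpha$. Interpolating between
these two estimates at scale $\tau$ yields $\sup|DW|\to0$ as
$\tau\to0$.

Thus $D\psi_\tau\to\pi e_0$ and $T\to L$ uniformly. By \eqref{normal},
for small $\tau$ we have $\cN(T,y,D\psi_\tau)<\kappa$. Then $T_z>0$, so
$0<T(0,\cdot)<L$. Hence \eqref{adm} holds, $\tau\in I$, and $S_\tau$
tends to the exit.

Let $(0,\tau_*)$ be the component of $I$ that contains these values. For
each $y$, the function $\tau\mapsto f_\tau(y)$ is continuous and
strictly decreasing, from $L$ to a limit $f_*(y)$. So each point of
$\{f_*(y)<t<L\}$ lies on exactly one of the fronts.

Suppose that \eqref{alt} fails. By monotonicity of the fronts,
$\inf f_*>0$. Also there are $\kappa<c_*$ and $\tau_i\uparrow\tau_*$
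such that $|\nabla\fei_{\tau_i}|\le\kappa$ behind the shock. With this
$\kappa$, the transform of $\fei_{\tau_i}$ is $\psi_{\tau_i}$, which
converges in $C^1$ to $\psi_{\tau_*}$. The limit satisfies
$\cN\le\kappa$ and $0<f_*=\psi_{\tau_*}(0,\cdot)<L$. Hence
$\tau_*\in I$, which is impossible for an endpoint of a component of an
open set.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
In \eqref{weak} take test functions that equal $1$ upstream of the
outlet and depend only on $X_1$ in it. We find that the flux of
$A(\nabla\fei)$ through every section of the outlet is
\begin{equation}\label{flux}
m(\fei)=\int_{\Sigma^0}|J|+\int_{\Omega^-}\di J>0.
\end{equation}
Since the flow is uniformly subsonic, there is a unique $v\in(0,c_*)$
with $\rho(v^2)v\,|\Sigma^\infty|=m(\fei)$.

In the outlet put $g=\fei-vX_1$ and $V=A(\nabla\fei)-A(v\nabla X_1)$.
The field $V$ is divergence free and tangent to the wall, and its flux
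through each section is zero. Let $\bar g(X_1)$ be the mean of $g$ over
a section. For a compactly supported cutoff $\eta(X_1)\ge0$, strong
monotonicity gives, with some $\lambda_0>0$,
\[
\lambda_0\int\eta|\nabla g|^2\le\int\eta\,V\cdot\nabla g
=-\int(g-\bar g)\,V\cdot\nabla\eta\le C\int|\eta'|\,dX_1,
\]
because $V$ and $g-\bar g$ are bounded. Hence $\nabla g\in L^2$.

Now let $\fei_1,\fei_2$ be distinct solutions with $v_1\ge v_2$, and put
$w=\fei_1-\fei_2=u_2-u_1$.

\smallskip
\textsc{Case 1.} $v_1>v_2$. The mean of $w$ over a section is
$(v_1-v_2)X_1+O(X_1^{1/2})$, and its oscillation there is bounded. So
$w>0$ on distant sections, and Theorem \ref{t1} gives $S_2\prec S_1$.

\smallskip
\textsc{Case 2.} $v_1=v_2$. Then $\nabla w\in L^2$. We use a test
function familiar from the dam problem \cite{CC}. Let
$H_\eps(w)=\min(w^+/\eps,1)$. Let $\eta$ equal $1$ upstream of the
section $X_1=R_1$ of the outlet, and decrease linearly to $0$ at
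$X_1=R_1+1$. Put $V_i=(A(\nabla\fei_i)-J)\mathbf 1_{\Omega_i^+}$.
Subtract the two identities \eqref{weak}, with
$\zeta=\eta H_\eps(w)$. Since $\{w>0\}\subset\Omega_2^+$ and
$\di J\ge0$, we obtain $\int(V_1-V_2)\cdot\nabla\zeta\le0$. Therefore
\begin{equation}\label{kato}
\frac1\eps\int_{\{0<w<\eps\}}\eta\,(V_1-V_2)\cdot\nabla w
\le C\int|\nabla w||\nabla\eta|.
\end{equation}

On $U=\Omega\cap\Omega_1^+\cap\Omega_2^+$ we have
$V_1-V_2=B\nabla w$, with $B$ bounded and uniformly positive. On
$\Omega_2^+\setminus\Omega_1^+$ we have $w=u_2$, and the integrand on
the left is $-\eta V_2\cdot\nabla u_2$. By Theorem \ref{t1}, the function
$V_2\cdot\nabla u_2$ is continuous up to $S_2$. It vanishes there by
\eqref{rh}, since $\nabla u_2$ is normal to $S_2$. The set
$\{0<u_2<\eps\}$ lies within distance $O(\eps)$ of $S_2$ and has measure
$O(\eps)$. So this part of the left side of \eqref{kato} tends to zero
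with $\eps$. The right side tends to zero as $R_1\to\infty$.
Consequently, for every compact $U'\subset U$,
\[
\lim_{\eps\to0}\frac1\eps\int_{U'\cap\{0<w<\eps\}}|\nabla w|^2=0.
\]

Test $\di(B\nabla w)=0$ with $\xi H_\eps(w)$, where
$\xi\in C_c^\infty(U)$, and let $\eps\to0$. We obtain
$\di(B\nabla w^+)=0$ in $U$. The set $U=\{t>\max(f_1,f_2)\}$ is
connected. By Harnack's inequality, either $w>0$ throughout $U$ or
$w\le0$ throughout $U$. In both cases $\fei_1$ and $\fei_2$ are ordered
on all distant sections, and Theorem \ref{t1} shows that their fronts
are strictly ordered.

\smallskip
Assertions (1) and (2) now follow from \eqref{flux}. If $k\equiv1$, then
$\di J=0$ and $m(\fei)$ does not depend on $\fei$. If
$\nabla k\cdot\nabla\Phi>0$ in $\{\Phi<\ell\}$, then $\di J>0$ there,
and $S_2\prec S_1$ implies $m(\fei_2)<m(\fei_1)$, that is, $v_2<v_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t4}]
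Uniqueness follows from Theorem \ref{t3}. For existence we first make
the constants independent of $M$. The radial speed $q_M(r)$ satisfies
$r^{n-1}\rho q_M=m$, where $m\to0$ as $M\to\infty$. By the implicit
function theorem, applied to $\rho/m$ with parameter $m^{\gamma-1}$, we
have $q_M\to q_{\max}$ in $C^\infty([r^0,r^1+1])$. Take $\Phi=g_M(R)$,
where
\[
g_M(r^0)=0,\qquad g_M'=\chi q_M+(1-\chi)C_3,\qquad \ell=g_M(r^1).
\]
Here $\chi$ is a cutoff equal to $1$ on $[r^0,r^1]$ and supported close
to this interval, and $C_3$ is large. Then $(H)$ holds for large $M$,
and the limit $g_\infty(R)$ also has gradient larger than $c_*$.

Construct $\Theta$ as in Lemma \ref{coord} for $g_\infty(R)$, and for
finite $M$ use the coordinates $\Theta(g_\infty(g_M^{-1}(t)),y)$. In the
outlet all coefficients are independent of $t$. Moreover $J$ is $m$
times a fixed field. Fix $\kappa=c_*/2$ and cut the nozzle at $\Phi=L$,
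where $L\ge\ell+2$. Then \eqref{struct} holds uniformly in $L$ and in
large $M$, $s=0$, and
\[
|\tilde a(x,0)|=|j(x)|\le Cm.
\]

Let $\tau\ge1$ and $W=\psi_\tau-(L-\tau)$, and let $\bar W(z)$ be the
mean of $W$ over $\Sigma$. With $\eta=e^{-\delta|z-z_0|}$, use the test
function
\[
\zeta=\eta W+\int_z^\tau\eta'\bar W\,dz',\qquad
D\zeta=\eta\,DW+\eta'(W-\bar W)e_0.
\]
For a fixed small $\delta$, \eqref{struct} and Poincar\'e's inequality
on $\Sigma$ give
\[
\int\eta|D\psi_\tau|^2\le Cm^2\int\eta\le Cm^2,
\]
uniformly in $z_0$, $\tau$ and $L$. By \eqref{holder} and interpolation,
$\sup|D\psi_\tau|\to0$ as $M\to\infty$, uniformly in $\tau\ge1$ and $L$.
So for $M\ge M_0$ we have $\cN(T,y,D\psi_\tau)\le\kappa$ and
$|D\psi_\tau|\le1/2$, and the oscillation of $\psi_\tau(0,\cdot)$ is at
most $c_*\delta_0/2$.

Let $(t_0,y_0)$ be the given point. Then
$c_*\delta_0\le t_0\le\ell-c_*\delta_0$. The continuous function
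$\tau\mapsto\psi_\tau(0,y_0)$ differs from $L-\tau$ by at most $\tau/2$.
Hence it takes the value $t_0$ at some $\tau=\tau_L>1$, and
$\tau_L\to\infty$ as $L\to\infty$. The function $\psi_{\tau_L}$
satisfies \eqref{adm}. By \eqref{holder}, a subsequence converges in
$C^1_{\rm loc}([0,\infty)\times\bar\Sigma)$. The limit $\psi$ satisfies
\eqref{hod} for compactly supported $\zeta$, as well as
$\cN\le\kappa$, $0<\psi(0,\cdot)<\ell$ and $\psi(0,y_0)=t_0$. Reversing
the transform gives the required solution.
\end{proof}

\begin{remark}
The argument of Case 2, with $\eta\equiv1$, also applies in a finite
nozzle. It shows that two distinct solutions with the same mass flux
distribution $A(\nabla\fei)\cdot N$ on the exit have disjoint fronts.
\end{remark}

\begin{remark}
Suppose that $\nabla k\cdot\nabla\Phi>0$ in Theorem \ref{t2}. Formula
\eqref{flux} then shows that the total outflow
$\int_{\Sigma^1}A(\nabla\fei_\tau)\cdot N$ is continuous and strictly
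decreasing in $\tau$. It may therefore be prescribed in place of $\tau$.
Reducing it moves the shock upstream, as in the description of Courant
and Friedrichs.
\end{remark}

\begin{remark}
Some lower bound on $M$ is necessary in Theorem \ref{t4}. If the diffuser
has a section of smaller area than the entry, then for $M$ close to $1$
no subsonic flow can carry the incoming mass flux through it.
\end{remark}

\end{document}
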